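\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathrm F}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\norm}[1]{\lVert #1\rVert}
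\newcommand{\av}[1]{\langle #1\rangle}

\title[The maximum number of Latin transversals]{The Asymptotic Maximum Number of Transversals in a Latin Square}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05B15; Secondary 05A16, 05D15, 15A15}
\keywords{Latin squares, transversals, permanents, approximate characters}

\begin{document}

\begin{abstract}
Let $T_n$ be the largest number of transversals in a Latin square of order
$n$. Work of Taranenko and of Glebov and Luria determines $T_n$ up to a factor
$e^{o(n)}$. We prove that
\[
T_n\sim e^{-1/2}\frac{(n!)^2}{n^{n-1}}\quad(n\not\equiv2\bmod4),
\qquad
T_n\sim \frac{e^{-1/2}}2\frac{(n!)^2}{n^{n-1}}\quad(n\equiv2\bmod4).
\]
The proof gives a formula, valid for every Latin square, that expresses the
number of transversals as a sum over approximate characters. We also show that
a square attaining a fixed fraction greater than one half of the first bound
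differs in $O(n)$ cells from the table of an abelian group.
\end{abstract}

\maketitle

\section{Introduction}

We regard a \emph{Latin square} of order $n$ as a set
$L\subseteq X\times Y\times Z$ of $n^2$ \emph{cells} in which any two
coordinates determine exactly one cell. Here $X,Y,Z$ are disjoint $n$-sets of
rows, columns and symbols, and the elements of $V=X\cup Y\cup Z$ are called
\emph{lines}. A \emph{transversal} is a set of $n$ cells meeting every line
once. Let $T(L)$ be the number of transversals of $L$, let $T_n$ be its maximum
over squares of order $n$, and put
\[
N_n=e^{-1/2}\frac{(n!)^2}{n^n}.
\]

The problem of estimating $T_n$ was posed by Wanless; see \cite{MMW,Wanless}
for its background. We determine $T_n$ up to a factor $1+o(1)$.

McKay, McLeod and Wanless \cite{MMW} proved $b^n\le T_n\le c^n\sqrt n\,n!$ for
$n\ge5$, with $b\approx1.719$ and $c\approx0.614$. Taranenko \cite{Taranenko}
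obtained $T_n\le((1+o(1))n/e^2)^n$. Glebov and Luria \cite{GL} gave an entropy
proof and a matching lower bound, and Kwan \cite{Kwan} showed that almost every
square attains this estimate. At that precision, a random square cannot be
distinguished from an extremal one.

Sharper results are known for special squares, through the circle method of
Eberhard, Manners and Mrazovi\'c. They proved $T(L)\sim nN_n$ for cyclic groups
of odd order \cite{EMM1}, then $T(L)\sim|G^{\mathrm{ab}}|N_n$ for every group
$G$ satisfying the Hall--Paige condition \cite{EMM2}, and $T(L)\sim N_n$ under
a spectral quasirandomness condition \cite{EMM3}. These papers are the closest
to ours. To our knowledge, the upper bounds available for arbitrary squares all
exceed $N_n$ by a superpolynomial factor. The corresponding extremal problem
for Hamilton cycles in tournaments was recently solved by Divoux and Wang
\cite{DW}.

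\begin{theorem}[Maximum number of transversals]\label{thm:main}
As $n\to\infty$,
\[
T_n=\begin{cases}
(1+o(1))\,nN_n,&n\not\equiv2\pmod4,\\
(\tfrac12+o(1))\,nN_n,&n\equiv2\pmod4.
\end{cases}
\]
\end{theorem}

\begin{theorem}[Stability]\label{thm:stability}
Fix $0<\varepsilon\le1/2$. If $n$ is sufficiently large and
$T(L)\ge(\frac12+\varepsilon)nN_n$, then $X$, $Y$ and $Z$ can be identified
with an abelian group of order $n$, whose elements sum to zero, so that
$x+y+z=0$ for all but at most
$\bigl(\frac12\log\frac1{2\varepsilon}+o(1)\bigr)n$ cells $(x,y,z)\in L$.
\end{theorem}

Both theorems rest on a formula for $T(L)$. A \emph{phase} is a function $\chi$
from $V$ to the unit circle. It gives the cell $(x,y,z)$ the value
$\omega_\chi(x,y,z)=\chi(x)\chi(y)\chi(z)$. Let $a(\chi)$ be the average of
$\omega_\chi$ over $L$, and $r_v(\chi)$ its average over the cells on the line
$v$. Put
\begin{equation}\label{eq:weight}
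\delta(\chi)=1-|a(\chi)|,\qquad
w(\chi)=a(\chi)^{-2n}\prod_{v\in V}\overline{\chi(v)}\,r_v(\chi),
\end{equation}
the latter when $a(\chi)\ne0$. Call $\chi$ \emph{balanced} if every $r_v(\chi)$
is real and nonnegative. In that case the AM--GM inequality gives
\begin{equation}\label{eq:weight-bound}
|w(\chi)|\le a(\chi)^n\le e^{-n\delta(\chi)}.
\end{equation}
An \emph{approximate character} is a phase with $\delta(\chi)\le\delta_0$,
where $\delta_0>0$ is a small absolute constant. Two approximate characters are
\emph{equivalent} if $|\sum_{x\in X}\chi(x)\overline{\chi'(x)}|>n/2$.
Lemma~\ref{lem:classes} shows that this is an equivalence relation and that
every class has a balanced member.

\begin{theorem}[Transversal formula]\label{thm:formula}
Let $L$ be any Latin square of order $n$, and let $\cP$ consist of one balanced
member of each class of approximate characters. Then
\[
\frac{T(L)}{N_n}=\sum_{\chi\in\cP}w(\chi)
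+o\Bigl(\sum_{\chi\in\cP}e^{-n\delta(\chi)/4}\Bigr)+O(e^{-cn})
\]
for an absolute constant $c>0$, uniformly in $L$ and $\cP$.
\end{theorem}

\begin{corollary}[Squares without abelian structure]\label{cor:generic}
Suppose that every phase with $|\sum_{x\in X}\chi(x)|\le n/2$ satisfies
$\delta(\chi)\ge5(\log n)/n$. Then $T(L)=(1+o(1))N_n$.
\end{corollary}

\begin{remark}[Constants and uniformity]
We assume throughout that $n$ is large, and all estimates are uniform in $L$.
Unless stated otherwise, $c$ and $C$ are positive absolute constants that may
change between occurrences. The constants of Section~\ref{sec:gamma} are fixed
first, then those of Section~\ref{sec:localization}, and $\delta_0$ is chosen
last.
\end{remark}

Our starting point is Li's treatment of permanents in his enumeration of Latin
rectangles \cite{Li}. For a matrix $E$ with zero line sums, he represents
$\per(J+E)/n!$, where $J$ is the all-ones matrix, as a Gamma average of a
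matching partition function. He shows that the cycle terms dominate, in
agreement with McCullagh's approximation \cite{McCullagh}. Now $T(L)$ is a
coefficient of the permanent of the $Y\times Z$ matrix that has a variable
$f(x)$ in each position $(y,z)$ with $(x,y,z)\in L$. By the Latin property,
subtracting the mean of $f$ produces a matrix with zero line sums. We apply the
Gamma representation to this matrix, and the shortest cycle term yields the
factor $e^{-1/2}$. Since our matrices are complex and have line norms of order
$n$, we replace Li's cluster expansion by an exponential moment estimate.

This calculation sees only the functions $f$ near one approximate character. To
show that nothing else contributes, we prove a general bound for the
multilinear coefficient of a polynomial. It loses only a factor $e^{o(n)}$, so
any exponential saving suffices and no quasirandomness is needed. The division
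into local terms and a remainder follows the major and minor arcs of
\cite{EMM1,EMM2,EMM3}.

\section{A coefficient theorem for forms controlled by a weak seminorm}
\label{sec:coefficient}

For a function $f$ on a finite set, $\av f$ is its average and
$\norm f_p=\av{|f|^p}^{1/p}$. The unnormalized Euclidean norm of a vector or
matrix is $\norm\cdot_\F$. We write $\gamma$ for a vector of independent
standard complex Gaussians, so $\E|\gamma_i|^2=1$.

A \emph{form} is a homogeneous polynomial of degree $n$ on $\C^n$. The form
$\Pi(f)=f_1\cdots f_n$ satisfies $|\Pi(f)|\le\norm f_2^n$. For a form $H$, define
\begin{equation}\label{eq:coefficient}
\cC(H)=\frac{n^n}{n!}[f_1\cdots f_n]H
=\frac{n^n}{n!}\,\E\bigl[H(\gamma)\overline{\Pi(\gamma)}\bigr].
\end{equation}

\begin{theorem}[Coefficient bound]\label{thm:coefficient}
Fix $B\ge1$ and $0<\theta\le1$. Let $\norm\cdot_\diamond$ be a seminorm on $\C^n$
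with
\begin{equation}\label{eq:weak}
\norm f_\diamond\le\norm f_2,\qquad
\E\norm\gamma_\diamond\le B\sqrt{(\log n)/n}.
\end{equation}
Suppose that a form $H$ satisfies, for all $f$,
\begin{equation}\label{eq:form-hypotheses}
|H(f)|\le\theta^n\norm f_2^n,\qquad
|H(f)|\le B^n\bigl(\norm f_\diamond+n^{-1/4}\norm f_2\bigr)^n.
\end{equation}
Then $|\cC(H)|\le(\theta+o(1))^n$, uniformly in $H$ and the seminorm.
\end{theorem}

\begin{remark}[Related methods]
The second bound in \eqref{eq:form-hypotheses} cannot be omitted, since
$\cC(\Pi)=n^n/n!$. Condition \eqref{eq:weak} resembles the low-complexity
hypotheses used in nonlinear large deviations \cite{CD,Eldan}. Here the
integrand in \eqref{eq:coefficient} oscillates, so our cutoffs must preserve
cancellation. Their construction combines an energy increment, as in \cite{FK},
with random sampling of constraints, as in \cite{Clarkson}.
\end{remark}

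We use the dual Sudakov inequality \cite[Section~3.3]{LT}: if a seminorm on a
Euclidean space has standard Gaussian mean $m$, then the Euclidean unit ball is
covered by at most $\exp(Cm^2/s^2)$ balls of radius $s$ in that seminorm. Under
\eqref{eq:weak}, the ball $\mathcal B=\{f:\norm f_2\le R\}$ therefore has an
$s$-net for $\norm\cdot_\diamond$ of size at most
\begin{equation}\label{eq:net}
n^{CB^2R^2/s^2}.
\end{equation}

\subsection{A partition with low-dimensional indicators}

Let $\pi_W$ denote orthogonal projection onto a complex subspace $W$.

\begin{lemma}[Partition of the ball]\label{lem:partition}
Assume \eqref{eq:weak}, and fix $R\ge1$ and $0<\sigma<1$. For some
$d=O_{B,R,\sigma}(\log^5n)$, there is a partition of $\mathcal B$ into at most
$e^d$ Borel sets $A$ with the following properties.
\begin{enumerate}
\item[(a)] There is a subspace $W_A$ of dimension at most $d$ such that
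$\norm{f-\pi_{W_A}f}_\diamond\le\sigma$ for all $f\in A$.
\item[(b)] On $\mathcal B$, the indicator of $A$ is a sum of at most $e^d$
functions $\Phi_{A,i}:\C^n\to\{0,\pm1\}$, each a Borel function of at most $d$
linear functionals.
\end{enumerate}
\end{lemma}

\begin{proof}
For each point $u$ of a $\sigma/4$-net, choose by Hahn--Banach a linear
functional $\varphi$ with $|\varphi|\le\norm\cdot_\diamond$ and
$\varphi(u)=\norm u_\diamond$. This gives a set $\cD_0$ of $n^{O(1)}$ functionals.
If $f\in\mathcal B$ and $\norm f_\diamond>\sigma$, then $|\varphi(f)|>\sigma/2$
for some $\varphi\in\cD_0$.

Put $k=\lceil\log_2|\cD_0|\rceil+2$ and $t_j=\sigma/2-j\sigma/(4k)$. Form
$\cD_{j+1}$ by retaining each member of $\cD_j$ independently with probability
$1/2$, and let
\[
S_j(f)=\{\varphi\in\cD_j:|\varphi(f)|>t_j\}\qquad(0\le j\le k).
\]
Take a $\sigma/(8k)$-net $\mathcal N$ as in \eqref{eq:net}, and choose an integer
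$q=O(\log^3n)$ with $k|\mathcal N|2^{-q}\le1/4$. By a union bound, we can fix the
samples so that $\cD_k=\varnothing$ and the following holds for all
$u\in\mathcal N$ and $j<k$: if more than $q$ members of $\cD_j$ satisfy
$|\varphi(u)|>t_j-\sigma/(8k)$, then one of them lies in $\cD_{j+1}$.
Approximating $f\in\mathcal B$ by a point of $\mathcal N$ gives
\begin{equation}\label{eq:few}
S_{j+1}(f)=\varnothing\quad\Longrightarrow\quad|S_j(f)|\le q.
\end{equation}

The \emph{outcome} of $f$ is the pair $(j,S_j(f))$ for the largest $j$ with
$S_j(f)\ne\varnothing$, or $(0,\varnothing)$ if there is no such $j$. For
$S\subseteq\cD_j$ with $|S|\le q$, put
\[
I_{j,S}(f)=\sum_{S\subseteq S'\subseteq\cD_j,\ |S'|\le q}
(-1)^{|S'\setminus S|}\,\1\{S'\subseteq S_j(f)\}.
\]
This equals $\1\{S_j(f)=S\}$ whenever $|S_j(f)|\le q$. We claim that, on
$\mathcal B$, the indicator of the outcome $(j,S)$ is exactly
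\begin{equation}\label{eq:outcome}
I_{j,S}(f)\prod_{i>j}I_{i,\varnothing}(f).
\end{equation}
Indeed, let $j^*$ be the index of the true outcome. By \eqref{eq:few}, every
factor with index at least $j^*$ equals the corresponding indicator. This proves
the claim if $j\ge j^*$. If $j<j^*$, the factor $I_{j^*,\varnothing}(f)$ is zero.

Start with $W_0=\{0\}$. Given $W_i$, find the outcome of
$f^{(i)}=f-\pi_{W_i}f\in\mathcal B$. If it is $(0,\varnothing)$, stop; then
$\norm{f^{(i)}}_\diamond\le\sigma$. If it is $(j,S)$ with $S\ne\varnothing$, obtain
$W_{i+1}$ by adjoining to $W_i$ the vectors representing the functionals in $S$.
These functionals have norm at most one for $\norm\cdot_2$, and $t_j\ge\sigma/4$,
so $\norm{f^{(i+1)}}_2^2\le\norm{f^{(i)}}_2^2-\sigma^2/16$. The process stops
after $O(1)$ rounds.

Partition $\mathcal B$ according to the sequence of outcomes. That sequence
determines every $W_i$, so its indicator is a product of $O(1)$ expressions
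\eqref{eq:outcome}, each evaluated at a fixed linear image of $f$. Expanding
gives $(|\cD_0|+1)^{O(qk)}$ signed indicators, each involving $O(qk)$
functionals. There are at most $(k(|\cD_0|+1)^q)^{O(1)}$ sequences, and the final
subspace has dimension $O(q)$.
\end{proof}

\subsection{Terms of low transverse degree}

For a form $H$ and a subspace $W$, write
\[
H_{W,j}(f)=[t^j]\,H\bigl(\pi_Wf+t(f-\pi_Wf)\bigr).
\]

\begin{lemma}[Gaussian norm bound]\label{lem:transverse}
Suppose that $|H(f)|\le\norm f_2^n$, that $\dim W\le d$, and that $j\le\beta n$
with $0<\beta\le1/2$. Then
\[
\frac{n^n}{n!}\,\E|H_{W,j}(\gamma)|^2
\le(n+1)^d\bigl((1+\beta)(4/\beta)^\beta\bigr)^n.
\]
\end{lemma}

\begin{proof}
For unit vectors $u\in W$ and $u'\perp W$, apply Cauchy's estimate to
$H(u+tu')$ on $|t|=\sqrt\beta$. By homogeneity in each part, for all $u\in W$ and
$u'\perp W$ we obtain
\[
|H_{W,j}(u+u')|^2\le(1+\beta)^n\beta^{-j}\norm u_2^{2(n-j)}\norm{u'}_2^{2j}.
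\]
When $u+u'=\gamma$, the variables $n\norm u_2^2$ and $n\norm{u'}_2^2$ are
independent Gamma variables of shapes at most $d$ and $n$. Hence
\[
\E\norm u_2^{2(n-j)}\le(n+1)^d\frac{(n-j)!}{n^{n-j}}
\le(n+1)^d\,2^j\frac{n!}{n^n},\qquad
\E\norm{u'}_2^{2j}\le2^j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coefficient}]
Fix $0<\beta\le1/2$. Choose $R\ge3$ with $2e^{-R^2/4}\le\theta/e$, and then
$\sigma$ with $BR(R+2)\sigma^\beta\le\theta/e$. Apply Lemma~\ref{lem:partition}
and put
\[
\widetilde H=\sum_{A,i}\ \sum_{j\le\beta n}\Phi_{A,i}\,H_{W_A,j}.
\]
For $f\in A$, the second bound in \eqref{eq:form-hypotheses} and Cauchy's
estimate on $|t|=1/\sigma$ give $|H_{W_A,j}(f)|\le(B(R+2))^n\sigma^j$. Thus
$|(H-\widetilde H)\Pi|\le n(\theta/e)^n$ on $\mathcal B$.

Outside $\mathcal B$, Cauchy's estimate on $|t|=1$ gives
$|(H-\widetilde H)\Pi|\le e^{o(n)}\norm f_2^{2n}$. Let $y=\norm\gamma_2^2$. Since
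$y\le e^{y/4}$ for $y\ge9$,
\[
\E[y^n;\,y>R^2]\le e^{-nR^2/4}\,\E e^{ny/2}=(2e^{-R^2/4})^n\le(\theta/e)^n.
\]
As $n^n/n!\le e^n$, replacing $H$ by $\widetilde H$ in the expectation in
\eqref{eq:coefficient} changes $\cC(H)$ by at most $e^{o(n)}\theta^n$.

Consider one summand $\Phi H_{W,j}$ of $\widetilde H$. There is a subspace
$W'\supseteq W$ of dimension at most $2d$ such that $\Phi(f)$ depends only on
$\pi_{W'}f$. The polynomial $H_{W,j}$ has degree at most $j$ in $f-\pi_{W'}f$.
Multiplying this component by a unit complex number preserves both $\Phi$ and the
Gaussian measure. Therefore
\[
\E\bigl[\Phi H_{W,j}\overline\Pi\bigr]
=\sum_{l\le j}\E\bigl[\Phi H_{W,j}\overline{\Pi_{W',l}}\bigr].
\]
Apply Cauchy--Schwarz, and then Lemma~\ref{lem:transverse} to $\theta^{-n}H$ and to
$\Pi$. There are $e^{o(n)}$ summands, so
\[
|\cC(H)|\le e^{o(n)}\theta^n\bigl((1+\beta)(4/\beta)^\beta\bigr)^n.
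\]
Since $\beta$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{Latin squares and their permanent forms}\label{sec:forms}

For $f\in\C^X$, let $A_f$ be the $Y\times Z$ matrix with entry $f(x)$ in position
$(y,z)$ whenever $(x,y,z)\in L$. Put
\[
F(f)=\frac{\per A_f}{n!},\qquad M_f=\frac{A_f}n,\qquad
\norm f_*=\norm{M_f}_\op.
\]
A term of $\per A_f$ contains each variable once precisely when it comes from a
transversal. Hence
\begin{equation}\label{eq:T-coefficient}
T(L)/N_n=e^{1/2}\,\cC(F).
\end{equation}
We have $A_f=\sum_xf(x)P_x$ for permutation matrices $P_x$, so
\[
|\av f|\le\norm f_*\le\norm f_1\le\norm f_2=\norm{M_f}_\F,
\]
and all row and column sums of $M_f$ equal $\av f$.

Let $\Lambda(f,g,h)$ be the average of $f(x)g(y)h(z)$ over $L$. Then $\norm f_*$
is the maximum of $|\Lambda(f,g,h)|$ over $\norm g_2=\norm h_2=1$. In particular,
\begin{equation}\label{eq:young}
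|\Lambda(f,g,h)|\le\norm f_1\norm g_2\norm h_2,
\end{equation}
and the same holds with the three functions permuted.

Let $u\in\C^X$ be either $\gamma$ or a vector of independent centred variables
bounded by $3$. The matrix Gaussian and Hoeffding inequalities
\cite[Theorems~1.5 and~1.3]{Tropp}, applied to $n^{-1}\sum_xu(x)P_x$ and its
self-adjoint dilation, give
\begin{equation}\label{eq:tail}
\Prob(\norm u_*\ge s)\le4n\,e^{-ns^2/72}\qquad(s>0).
\end{equation}
Thus $\norm\cdot_*$ satisfies \eqref{eq:weak} with an absolute constant.

The next proof is a standard use of Wick's formula; compare the bounds for
positive semidefinite matrices in \cite{HN}.

\begin{lemma}[Spectral bound for the permanent]\label{lem:crude}
For all $f\in\C^X$,
\[
|F(f)|\le e^{n^{3/4}}\bigl(\norm f_*+n^{-1/4}\norm f_2\bigr)^n
\le e^{2n^{3/4}}\norm f_2^n.
\]
\end{lemma}

\begin{proof}
Assume $\norm f_2=1$. Let $M_f=U_1DU_2^*$ be a singular value decomposition, with
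singular values $s_1\ge s_2\ge\cdots$. Wick's formula gives
\[
\per M_f=\E\bigl[\Pi(U_1D^{1/2}\gamma)\overline{\Pi(U_2D^{1/2}\gamma)}\bigr].
\]
Hence $|\per A_f|\le\E S^n$, where $S=\sum_is_i|\gamma_i|^2$. With
$\rho=s_1+n^{-1/4}$, we have $S^n\le n!\rho^ne^{S/\rho}$ and
\[
\E e^{S/\rho}=\prod_i(1-s_i/\rho)^{-1}
\le\exp\Bigl(n^{1/4}\sum_is_i\Bigr)\le e^{n^{3/4}}.\qedhere
\]
\end{proof}

\section{A Gamma representation for the local terms}\label{sec:gamma}

\subsection{Matching sums as exponential moments}

For an $n\times n$ matrix $M$, let
$Z_M(s)=\sum_{\mathcal M}s^{|\mathcal M|}\prod_{e\in\mathcal M}M_e$, summed over the
matchings of $K_{n,n}$. Let $U$ be a Gamma variable of shape $n+1$, and put
\[
\mu_k=\E(n/U)^k=\frac{n^k(n-k)!}{n!}\qquad(0\le k\le n).
\]
Then $\mu_k\le(n^n/n!)^{k/n}\le e^k$, and $\mu_k\to1$ for fixed $k$. Li's Gamma
representation \cite[Section~2.1]{Li} is the polynomial identity
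\begin{equation}\label{eq:gamma}
\frac{\per(J+nM)}{n!}=\E Z_M(n/U)=\sum_{k=0}^n\mu_k\,[s^k]Z_M(s).
\end{equation}
It holds because a matching of size $k$ has $(n-k)!$ completions.

Let $\xi_v=2e^{i\vartheta_v}$ for $v\in V$, where the angles are independent with
density $(1+\cos\vartheta)/(2\pi)$. Then $\E\xi_v=1$ and $\E\xi_v^k=0$ for
$k\ge2$. Write $\xi,\eta,\zeta$ for the restrictions of this family to $X,Y,Z$,
and use a prime for subtraction of $1$. Thus
\begin{equation}\label{eq:xi}
|\xi_v'|\le3,\qquad \E\xi_v'=0,\qquad \E\xi_v'^2=-1,\qquad
\E e^{t\xi_v'}=(1+t)e^{-t}.
\end{equation}
Taking expectations removes every monomial with a repeated variable, so
\begin{equation}\label{eq:Z-moment}
Z_M(s)=\E\exp(s\,\eta\T M\zeta).
\end{equation}
For the same reason, a homogeneous polynomial $P$ of degree $m\le n$ on $\C^X$
satisfies
\begin{equation}\label{eq:C-moment}
\cC\bigl(\av f^{n-m}P(f)\bigr)
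=\mu_m\sum_{|I|=m}\Bigl[\prod_{x\in I}f(x)\Bigr]P=\mu_m\,\E P(\xi).
\end{equation}

For a vector $b$ and a matrix $Q$ with $\norm Q_\op\le1/6$, we have
\begin{equation}\label{eq:subgaussian}
\E|\exp(b\T\xi')|\le e^{9\norm b_\F^2/2},\qquad
\E\exp\norm{Q\xi'}_\F^2\le e^{36\norm Q_\F^2}.
\end{equation}
The first inequality is Hoeffding's lemma. For the second, write
$\exp\norm{Q\xi'}_\F^2=\E_\gamma|\exp(2\gamma\T Q\xi')|$, apply the first, and use
$\E\exp(18\norm{Q\T\gamma}_\F^2)=\det(I-18Q^*Q)^{-1}$.

\begin{lemma}[The leading cycle term]\label{lem:cycle}
There is an absolute constant $0<c_0<1$ such that the following hold for complex
matrices $M$.
\begin{enumerate}
\item[(a)] If $\norm M_\op\le c_0$ and $|s|\le3$, then
$\E|\exp(s\,\eta'{}\T M\zeta')|\le\exp(C\norm M_\F^2)$ and
\[
\E|\exp(s\,\eta\T M\zeta)|\le
\exp\bigl(C(|\1\T M\1|+\norm{M\1}_\F^2+\norm{M\T\1}_\F^2+\norm M_\F^2)\bigr).
\]
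\item[(b)] If $\norm M_\op=o(1)$ and $\norm M_\F=O(1)$, then
\[
\E\exp(\eta'{}\T M\zeta')=\exp\bigl(\tfrac12\tr(M\T M)\bigr)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Applying \eqref{eq:subgaussian} first to $\eta'$ and then to $\zeta'$ proves the
first bound in (a), even for $|s|\le9$. For the second, expand
\[
\eta\T M\zeta=\1\T M\1+\eta'{}\T M\1+\1\T M\zeta'+\eta'{}\T M\zeta'
\]
and apply H\"older's inequality to the three random terms.

For (b), put $u=M\zeta'$. By \eqref{eq:xi}, the expectation over $\eta$ is
$\prod_y(1+u_y)e^{-u_y}$. We have $\E\norm u_\F^2=O(1)$ and
$\E\sum_y|u_y|^4=O(\norm M_\op^2\norm M_\F^2)=o(1)$. Also, $\sum_yu_y^2$ has mean
$-\tr(M\T M)$ and variance $O(\norm{M\T M}_\F^2)=o(1)$. The product therefore
differs from $\exp(\frac12\tr(M\T M))$ by $o(1)$ in probability. It is bounded in
$L^2$ by (a), so its expectation has the same asymptotic value.
\end{proof}

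\subsection{The truncated expansion}

Let $\Omega:L\to\C$, viewed also as a $Y\times Z$ matrix. Write $R_v$ for its
average on the line $v$, and $R_0$ for its overall average. With $\circ$ denoting
the entrywise product, define
\[
P_m(u)=[t^m]\frac{\per(\Omega\circ(J+tA_u))}{n!},\qquad
\ell(\Omega)=\cC\Bigl(\sum_{m\le\varepsilon_0n}\av f^{n-m}P_m(f-\av f)\Bigr).
\]

\begin{proposition}[Local estimate]\label{prop:local}
There are absolute positive constants $\varepsilon_0\le1/10$, $c_1$ and $C_1$ with
the following properties.
\begin{enumerate}
\item[(a)] If $\norm{\Omega-1}_2\le c_1$, then $|\ell(\Omega)|\le e^{C_1(1+D)}$,
where $D=n|R_0-1|+\sum_v|R_v-1|^2$.
\item[(b)] If $\norm{\Omega-1}_2=o(1)$ and $\sum_v|R_v-1|=O(1)$, then
\[
\ell(\Omega)=e^{-1/2}e^{-2n(R_0-1)}\prod_{v\in V}R_v+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=\xi-\av\xi$, so that $|u_x|\le4$, and let
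\[
M(t)=\frac{\Omega\circ(J+tA_u)-J}n
=\frac{(\Omega-J)\circ(J+tA_u)}n+tM_u.
\]
Write $\psi_{k,m}=[s^kt^m]Z_{M(t)}(s)$. By \eqref{eq:gamma} and
\eqref{eq:C-moment},
\begin{equation}\label{eq:double-gamma}
\ell(\Omega)=\sum_{k\le n}\ \sum_{m\le\varepsilon_0n}\mu_k\mu_m\,\E\psi_{k,m}.
\end{equation}

Let $|t|\le3$. The first term of $M(t)$ has Frobenius norm at most $13c_1$, which
we make at most $c_0/2$. The event $\cG=\{\norm u_*\le c_0/6\}$ fails with
probability at most $e^{-cn}$, by \eqref{eq:tail} and $\norm u_*\le2\norm{\xi'}_*$.
We have $\norm{M(t)}_\op\le c_0$ for $|t|\le3$ on $\cG$, and for $|t|\le c_0/8$
always. Moreover, $\norm{M(t)}_\F=O(1)$.

Since $M_u$ has zero line sums,
\[
\1\T M(t)\1=n(R_0-1)+t\sum_x(R_x-1)u_x,\qquad
(M(t)\1)_y=R_y-1+t(Q_Yu)_y.
\]
Here $Q_Y$ is the $Y\times X$ matrix with entries $(\Omega-1)/n$, so
$\norm{Q_Y}_\F\le c_1$. The column sums have the same form with a matrix $Q_Z$. For
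$|s|\le3$ and $t$ as above, Lemma~\ref{lem:cycle}(a) bounds
$\E_{\eta,\zeta}|\exp(s\,\eta\T M(t)\zeta)|$ by
\[
\Xi=\exp\Bigl(C\Bigl(1+D+\Bigl|\sum_x(R_x-1)u_x\Bigr|
+\norm{Q_Yu}_\F^2+\norm{Q_Zu}_\F^2\Bigr)\Bigr).
\]
The vector $u$ is an orthogonal projection of $\xi'$. If $c_1$ is small, H\"older's
inequality and \eqref{eq:subgaussian} give $\E\Xi^2\le e^{C(1+D)}$. For the linear
term we use $e^{|b|}\le\sum_{j=0}^3|\exp(2i^jb)|$.

By \eqref{eq:Z-moment} and Cauchy's estimate, $|\psi_{k,m}|\le3^{-k-m}\Xi$ on $\cG$,
and $|\psi_{k,m}|\le3^{-k}(8/c_0)^m\Xi$ always. If $\varepsilon_0$ is small, the
complement of $\cG$ contributes at most
\[
Cn(8e/c_0)^{\varepsilon_0n}e^{-cn/2}(\E\Xi^2)^{1/2}=o(1)(\E\Xi^2)^{1/2}
\]
to \eqref{eq:double-gamma}. On $\cG$, we use $\mu_k\mu_m\le e^{k+m}$ and dominated
convergence to replace each $\mu_k\mu_m$ by $1$ and remove the cutoff. Thus, with
$\Theta=\eta\T M(1)\zeta$,
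\begin{equation}\label{eq:local-expectation}
\ell(\Omega)=\E[e^\Theta;\cG]+o(1)(\E\Xi^2)^{1/2},\qquad
\E[|e^\Theta|^2;\cG]\le\E\Xi.
\end{equation}
This proves (a).

In (b), we have $D=O(1)$ and
\[
\Theta=\frac1n\sum_{(x,y,z)\in L}(\Omega-1)(1+u_x)(1+\eta_y')(1+\zeta_z')
+\eta'{}\T M_u\zeta'.
\]
On expanding the sum, each term with at least two centred factors has second moment
$O(\norm{\Omega-1}_2^2)=o(1)$. In the remaining terms, replacing $u$ by $\xi'$ changes
$\Theta$ by $\av{\xi'}(\sum_x(R_x-1)+n\av{\eta'}\av{\zeta'})$, which is $o(1)$ in
probability.

Let $V_1=\{v:|R_v-1|>n^{-1/2}\}$, so $|V_1|=O(\sqrt n)$. Obtain $M^\circ$ from
$M_{\xi'}$ by setting to zero the entries of cells on lines in $V_1$. Both
$\sum_{v\notin V_1}|R_v-1|^2$ and $\norm{M^\circ-M_{\xi'}}_\F^2$ are $O(n^{-1/2})$.
Hence $\Theta-\Theta_1-\Theta_2\to0$ in probability, where
\[
\Theta_1=n(R_0-1)+\sum_{v\in V_1}(R_v-1)\xi_v',\qquad
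\Theta_2=\eta'{}\T M^\circ\zeta'.
\]
The variable $\Theta_1$ is bounded and independent of $(M^\circ,\Theta_2)$.

By \eqref{eq:tail}, the event $\cG'=\{\norm{M^\circ}_\op\le n^{-1/5}\}$ has probability
$1-o(1)$. Also, $\tr((M^\circ)\T M^\circ)=\av{\xi'^2}+o(1)$ is bounded and tends to
$-1$ in probability. Lemma~\ref{lem:cycle} gives $\E[e^{\Theta_2};\cG']\to e^{-1/2}$
and shows that $e^{\Theta_2}\1_{\cG'}$ is bounded in $L^2$. By uniform integrability,
\eqref{eq:local-expectation} and \eqref{eq:xi},
\[
\ell(\Omega)=e^{-1/2}\,\E e^{\Theta_1}+o(1)
=e^{-1/2}e^{n(R_0-1)}\prod_{v\in V_1}R_ve^{1-R_v}+o(1).
\]
Extending the product to $V$ multiplies it by $1+o(1)$. Finally,
$\sum_v(R_v-1)=3n(R_0-1)$.
\end{proof}

\section{Approximate characters}\label{sec:characters}

For functions defined on $X$, put $\cor(f,f')=|\av{f\overline{f'}}_X|$. For a phase
$\chi$, put
\[
\Delta(\chi)=\frac1n\sum_{v\in V}|1-r_v(\chi)|.
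\]
If $\chi$ is balanced, then $\Delta(\chi)=3\delta(\chi)$. Multiplying $\chi$ on $X$ by
a unit constant changes neither $\delta$ nor any correlation, and allows us to make
$a(\chi)\ge0$. In that case
$\Delta(\chi)\le3\norm{\omega_\chi-1}_2=3\sqrt{2\delta(\chi)}$.

\begin{lemma}[Correlation dichotomy]\label{lem:dichotomy}
Let $\chi$ and $\chi'$ be phases.
\begin{enumerate}
\item[(a)] We have $\norm{\omega_\chi-1}_2^2\le\frac23\Delta(\chi)$,
$\delta(\chi\chi')\le2\delta(\chi)+2\delta(\chi')$ and
$\Delta(\chi\chi')\le2\Delta(\chi)+2\Delta(\chi')$.
\item[(b)] The numbers $|\av\chi_X|$, $|\av\chi_Y|$, $|\av\chi_Z|$ are either all at
most $2\Delta(\chi)$ or all at least $1-3\Delta(\chi)$.
\item[(c)] If $\delta(\chi),\delta(\chi')\le\tau$, then $\cor(\chi,\chi')$ is within
$O(\sqrt\tau)$ of $0$ or $1$. If both phases are balanced, it is within $O(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
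The first bound in (a) follows from
$\norm{\omega_\chi-1}_2^2=2-2\operatorname{Re}a(\chi)$. The second follows from
$2\delta(\chi)=\min_{|t|=1}\norm{\omega_\chi-t}_2^2$. For the third, average
\[
1-\omega\omega'=(1-\omega)+(1-\omega')-(1-\omega)(1-\omega')
\]
over each line, and bound the last term by Cauchy--Schwarz and the first bound.

Denote the numbers in (b) by $p_X,p_Y,p_Z$, and assume that $p_X$ is the largest.
Averaging $\chi(x)\overline{\omega_\chi}=\overline{\chi(y)\chi(z)}$ over $L$ gives
$|p_X-p_Yp_Z|\le\Delta(\chi)$, because $y$ and $z$ are independent in a uniform cell.
Thus $p_X(1-p_X)\le\Delta(\chi)$. Either $p_X\le2\Delta(\chi)$, or
$p_X\ge1-2\Delta(\chi)$ and $p_Yp_Z\ge1-3\Delta(\chi)$.

For (c), make $a(\chi),a(\chi')\ge0$ and apply (a) and (b) to $\chi\overline{\chi'}$.
\end{proof}

For a class $\alpha$, write $\delta(\alpha)=\min_{\chi\in\alpha}\delta(\chi)$.

\begin{lemma}[Counting the classes]\label{lem:classes}
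Equivalence of approximate characters is an equivalence relation, and each class
$\alpha$ has a balanced member attaining $\delta(\alpha)$. There are $n^{O(1)}$
classes, of which at most $(1+o(1))n$ have $\delta(\alpha)\le n^{-2/3}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dichotomy}(c), equivalent phases have correlation
$1-O(\sqrt{\delta_0})$. This proves transitivity and shows that classes are compact.
A minimizer $\chi$ in a class is a local maximizer of $|a|$ among all phases; rotate it
so that $a>0$. Multiplying $\chi(v)$ by $e^{i\vartheta}$ changes $a$ to
$(a-r_v/n)+e^{i\vartheta}r_v/n$. Thus $r_v$ is a nonnegative multiple of the nonzero
number $a-r_v/n$, and so $r_v\ge0$.

Let $\chi=(f,g,h)$ and $\chi'=(f',g',h')$ be inequivalent and balanced. Then
$\Lambda(f,g,h)\ge1-\delta_0$, whereas
\[
|\Lambda(f',g,h)|=|\av{f'\overline f\,r(\chi)}_X|\le\cor(f,f')+\delta_0=O(\delta_0).
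\]
Hence $\norm{f-f'}_*\ge1/2$, and \eqref{eq:net} bounds the number of classes.

Finally, take $m$ inequivalent balanced phases with $\delta\le n^{-2/3}$. The Gram
matrix of their restrictions to $X$ has rank at most $n$, unit diagonal, and
off-diagonal entries $O(n^{-2/3})$. Cauchy--Schwarz for its eigenvalues gives
$m^2\le n(m+O(m^2n^{-4/3}))$, so $m\le(1+o(1))n$.
\end{proof}

\begin{lemma}[Nearly extremal functions]\label{lem:inverse}
If $\norm f_2=1$ and $\norm f_*\ge1-\tau$, where $\tau\le1$, then some phase $\chi$
satisfies $\delta(\chi)\le6\sqrt\tau$ and $\norm{f-\chi|_X}_2\le\sqrt{2\tau}$.
\end{lemma}

\begin{proof}
Choose $\norm g_2=\norm h_2=1$ with $|\Lambda(f,g,h)|\ge1-\tau$. By \eqref{eq:young},
each of $f,g,h$ has $\norm\cdot_1\ge1-\tau$, and so lies within $\sqrt{2\tau}$ of a
function of modulus one. Replacing them one at a time changes $\Lambda$ by at most
$3\sqrt{2\tau}$.
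\end{proof}

\section{Localization and the transversal formula}\label{sec:localization}

A \emph{base point} for an approximate character $\chi$ is a function
$b:V\to\C\setminus\{0\}$ whose restriction to $X$ satisfies
\[
\norm{b-\chi}_2\le\delta_0^{1/4},\qquad
\norm{1/b-\overline\chi}_2\le\delta_0^{1/4}.
\]
For $f\in\C^X$, put
\[
\varphi_b(f)=\av{f/b}_X,\qquad f_t=tf+(1-t)\varphi_b(f)\,b|_X,\qquad
F_b(f)=\sum_{m\le\varepsilon_0n}[t^m]F(f_t).
\]
Then $F_b$ is a form. Substituting $bf$ for $f$, and multiplying the rows and columns of
the matrix by the values of $b$ on $Y$ and $Z$, gives
\begin{equation}\label{eq:gauge}
\cC(F_b)=\ell(\Omega_b)\prod_{v\in V}b(v)^{-1},\qquad
\Omega_b(x,y,z)=b(x)b(y)b(z).
\end{equation}

\begin{proposition}[Localization]\label{prop:localization}
Choose any member of each class, and any base point $b$ for that member. Then
\[
\cC(F)=\sum_b\cC(F_b)+O(e^{-cn}).
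\]
\end{proposition}

\begin{proof}
We apply Theorem~\ref{thm:coefficient} to $H=F-\sum_bF_b$. Put
$\varepsilon_1=\varepsilon_0/10$. By Lemmas~\ref{lem:inverse} and
\ref{lem:dichotomy}(c), there is an absolute $\tau>0$ such that, provided
$\delta_0\le\tau$, every approximate character $\chi$ satisfies
\begin{equation}\label{eq:gap}
\norm u_2=1,\quad
\varepsilon_1/2\le\cor(u,\chi)\le1-\varepsilon_1/2
\quad\Longrightarrow\quad\norm u_*\le1-\tau.
\end{equation}
We take $\delta_0$ sufficiently small in terms of $\varepsilon_1$ and $\tau$.

Let $\norm f_2=1$. Fix a chosen member $\chi$ with base point $b$, and put
$p=\cor(f,\chi)$. If $b=\chi$, then $\norm{f_t}_2^2=p^2+|t|^2(1-p^2)$ and
$\cor(f_t,\chi)=p$. Passing to a general base point moves $f_t$ by at most
$3|1-t|\delta_0^{1/4}$. We use Lemma~\ref{lem:crude} and Cauchy's estimate in three
ranges.
\begin{enumerate}
\item[(i)] If $p\ge1-\varepsilon_1$, then $\norm{f_t}_2\le1+4\varepsilon_1$ on $|t|=2$.
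Hence $|F(f)-F_b(f)|\le e^{o(n)}2^{-\varepsilon_0n}(1+4\varepsilon_1)^n\le e^{-cn}$.
\item[(ii)] If $1/4\le p<1-\varepsilon_1$, then \eqref{eq:gap}, applied to
$f_t/\norm{f_t}_2$, gives $\norm{f_t}_*\le1-\tau/2$ on $|t|=1$. Hence
$|F_b(f)|\le e^{-cn}$.
\item[(iii)] If $p<1/4$, then $\norm{f_t}_2\le1/2$ on $|t|=1/4$. Hence
$|F_b(f)|\le e^{o(n)}4^{\varepsilon_0n}2^{-n}\le e^{-cn}$.
\end{enumerate}
Case (i) holds for at most one class. If $\norm f_*\ge1-\delta_0^2/36$, then it holds for
the class of the phase given by Lemma~\ref{lem:inverse}. So if it holds for no class,
Lemma~\ref{lem:crude} gives $|F(f)|\le e^{-cn}$. There are $n^{O(1)}$ classes, and thus
$|H(f)|\le\theta^n\norm f_2^n$ for an absolute $\theta<1$.

For the remaining hypotheses, define
\[
\norm f_\diamond=\max\bigl\{\norm f_*,\ \tfrac12\max_b|\varphi_b(f)|\bigr\}.
\]
Each $\varphi_b(\gamma)$ is Gaussian with variance at most $4/n$, so \eqref{eq:weak}
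holds. On $|t|=1$ we have $\norm{f_t}_*\le9\norm f_\diamond$ and
$\norm{f_t}_2\le9\norm f_2$. Lemma~\ref{lem:crude} now gives the second bound in
\eqref{eq:form-hypotheses} for any $B\ge10$.
\end{proof}

\begin{lemma}[Contribution of one class]\label{lem:contribution}
Let $\chi$ be an approximate character.
\begin{enumerate}
\item[(a)] If $\chi$ is balanced, it has a base point $b$ with
$|\cC(F_b)|\le Ce^{-n\delta(\chi)/2}$.
\item[(b)] If $\Delta(\chi)=O(1/n)$, then $\cC(F_\chi)=e^{-1/2}w(\chi)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) follows from \eqref{eq:gauge} and Proposition~\ref{prop:local}(b), because
$a=1+O(1/n)$ implies $e^{-2n(a-1)}=a^{-2n}+o(1)$.

For (a), put $\kappa=e^{-1-3C_1}$ and $\rho_v=\max\{r_v,\kappa\}$, and let $h$ be the
number of lines with $r_v<\kappa$. Take $b=\chi/\rho$ on $X\cup Y$ and $b=a^2\chi/\rho$
on $Z$. The numbers $e_v=1/\rho_v-1$ lie in $[0,1/\kappa]$ and have average at most
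$\delta/\kappa$ on each of $X,Y,Z$. For small $\delta_0$, it follows that $b$ is a base
point and that
\[
\Omega_b=a^2\omega_\chi(1+e_x)(1+e_y)(1+e_z)
\]
satisfies $\norm{\Omega_b-1}_2=O_\kappa(\sqrt\delta)\le c_1$ and
$R_v=r_v/\rho_v+O_\kappa(\delta)$. By pairwise independence of the coordinates of a cell,
\[
R_0=a^2\Bigl(a+\frac1n\sum_vr_ve_v+O_\kappa(\delta^2)\Bigr).
\]
Here $\sum_vr_ve_v=\sum_v(r_v/\rho_v-r_v)$ lies in $[3n\delta-h,\,3n\delta]$. Thus
$n|R_0-1|\le h+O_\kappa(n\delta^2)$ and $D\le3h+O_\kappa(n\delta^2)$. On the other hand,
\[
\prod_v|b(v)|^{-1}=a^{-2n}\prod_v\rho_v
\le a^{-2n}(e\kappa)^h\prod_ve^{r_v-1}
=e^{-3C_1h-n\delta+O(n\delta^2)}.
\]
Proposition~\ref{prop:local}(a) and \eqref{eq:gauge} give
$|\cC(F_b)|\le\exp(C_1-n\delta+O_\kappa(n\delta^2))$, which proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Fix $K>0$. For $\chi\in\cP$, use the base point $\chi$ if $\delta(\chi)\le K/n$, and the
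base point of Lemma~\ref{lem:contribution}(a) otherwise. By that lemma and
\eqref{eq:weight-bound},
\[
|e^{1/2}\cC(F_b)-w(\chi)|\le\bigl(Ce^{-K/4}+o_K(1)\bigr)e^{-n\delta(\chi)/4}.
\]
Sum over $\cP$, and use Proposition~\ref{prop:localization} and
\eqref{eq:T-coefficient}. Since $K$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Include the constant phase $1$ in $\cP$; its weight is $1$. By Lemma~\ref{lem:classes},
the other members satisfy
\[
\sum e^{-n\delta(\chi)/4}\le2n\cdot n^{-5/4}+n^{O(1)}e^{-n^{1/3}/4}=o(1).
\]
Now apply Theorem~\ref{thm:formula} and \eqref{eq:weight-bound}.
\end{proof}

\section{Squares with many transversals}\label{sec:extremal}

Until the proof of Theorem~\ref{thm:main}, assume that
$T(L)\ge(\frac12+\varepsilon)nN_n$ for a fixed $0<\varepsilon\le1/2$. Implied constants
may depend on $\varepsilon$.

\subsection{Recovering a group}

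Given a labelling $\lambda:V\to G$ by an abelian group, the \emph{defect} of a cell
$c=(x,y,z)$ is $d(c)=\lambda(x)+\lambda(y)+\lambda(z)$. The cell is \emph{defective} if
$d(c)\ne0$.

\begin{lemma}[Group labelling]\label{lem:labelling}
There are an abelian group $G$ of order $m=n+O(1)$ and a labelling $\lambda:V\to G$ with
the following properties.
\begin{enumerate}
\item[(a)] There are $O(n)$ defective cells.
\item[(b)] On each of $X,Y,Z$, the number $\nu(g)$ of lines labelled $g$ satisfies
$\sum_g|\nu(g)-1|=O(1)$.
\item[(c)] On each line, the frequency of any defect exceeds that of $0$ by at most
$O(1)$.
\item[(d)] $T(L)/N_n=\sum_{\alpha\in\widehat G}w(\alpha\circ\lambda)+o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each class $\alpha$, choose a balanced member $\chi_\alpha$ attaining
$\delta(\alpha)$. By Theorem~\ref{thm:formula}, \eqref{eq:weight-bound} and
Lemma~\ref{lem:classes}, there is $K=K(\varepsilon)$ such that the set $\Gamma_0$ of
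classes with $\delta(\alpha)\le K/n$ has size at least $(1+\varepsilon)n/2$. Let $\Gamma$
be the set of classes with $\delta(\alpha)\le n^{-3/4}$.

By Lemma~\ref{lem:dichotomy}, the product of two phases with $\delta\le n^{-3/4}$ has
$\delta\le n^{-2/3}$, and its class depends only on their classes. Multiplication by a
fixed phase preserves correlations. So, for $\alpha\in\Gamma$, the sets $\alpha\Gamma_0$
and $\Gamma_0$ have equal size, and Lemma~\ref{lem:classes} forces them to intersect.
Thus $\alpha$ contains $\chi_\beta\overline{\chi_{\beta'}}$ for some
$\beta,\beta'\in\Gamma_0$, and $\delta(\alpha)\le4K/n$. It follows that $\Gamma$ is
closed under products and conjugation. It is therefore an abelian group, whose order $m$
satisfies
\begin{equation}\label{eq:order}
(1+\varepsilon)n/2\le m\le(1+o(1))n.
\end{equation}
Let $G$ be its dual, written additively, and identify $\Gamma$ with $\widehat G$.

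For $\alpha,\beta\in\Gamma$, the phase $\chi_\alpha\chi_\beta\overline{\chi_{\alpha\beta}}$
has $\Delta=O(1/n)$ and is equivalent to $1$. By Lemma~\ref{lem:dichotomy}(b), its means
on $X,Y,Z$ have modulus $1-O(1/n)$. Given a cell $c^*$, put
$u_v(\alpha)=\chi_\alpha(v)\overline{\chi_\alpha(v^*)}$, where $v^*$ is the line through
$c^*$ of the same kind as $v$. Averaging over $c^*$ shows that it can be chosen with
\begin{equation}\label{eq:almost-hom}
\frac1n\sum_v\E_{\alpha,\beta}|u_v(\alpha)u_v(\beta)-u_v(\alpha\beta)|^2
+\E_\alpha|\omega_{\chi_\alpha}(c^*)-1|^2=O(1/n),
\end{equation}
where $\alpha$ and $\beta$ are independent and uniform in $\Gamma$.

We now use the Fourier analysis of the linearity test \cite{BCHKS}. For $u=u_v$, put
$\widehat u(g)=\E_\alpha u(\alpha)\overline{\alpha(g)}$. Then
\[
\operatorname{Re}\E_{\alpha,\beta}\,u(\alpha)u(\beta)\overline{u(\alpha\beta)}
=\sum_g|\widehat u(g)|^2\operatorname{Re}\widehat u(g)
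\le\max_g\operatorname{Re}\widehat u(g).
\]
Let $\lambda(v)$ attain the maximum. By \eqref{eq:almost-hom},
\begin{equation}\label{eq:rounding}
\frac1n\sum_v\E_\alpha|u_v(\alpha)-\alpha(\lambda(v))|^2=O(1/n).
\end{equation}
For a cell $c=(x,y,z)$, the product $u_xu_yu_z$ at $\alpha$ is
$\omega_{\chi_\alpha}(c)\overline{\omega_{\chi_\alpha}(c^*)}$. Therefore
$\E_{c,\alpha}|\alpha(d(c))-1|^2=O(1/n)$. This expectation is twice the proportion of
defective cells, which proves (a).

In particular, every phase $\alpha\circ\lambda$ has $\Delta=O(1/n)$. Sending $\alpha$ to
the class of $\alpha\circ\lambda$ defines an endomorphism of $\Gamma$. By
\eqref{eq:rounding}, it fixes all but $O(1)$ elements, so it is the identity. For
$\alpha\ne1$, Lemma~\ref{lem:dichotomy}(b) now shows that the three means of
$\alpha\circ\lambda$ are $O(1/n)$. Parseval's identity gives
$\sum_g(\nu(g)-n/m)^2=O(1)$. Thus $n/m$ is within $O(n^{-1/2})$ of an integer, which is
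$1$ by \eqref{eq:order}. This proves (b) and $m=n+O(1)$.

Only $O(1)$ lines contain more than $n/4$ defective cells. Simultaneously subtract from
the label of each such line its most frequent defect. Any line has only $O(1)$ cells
affected by changes on other lines, so (c) holds. Properties (a) and (b), and the classes
of the phases $\alpha\circ\lambda$, are preserved.

Finally, apply Proposition~\ref{prop:localization} with base points $\alpha\circ\lambda$
for $\alpha\in\Gamma$. By Lemma~\ref{lem:contribution}(a), the other classes can be given
base points with total contribution at most $n^{O(1)}e^{-n^{1/4}/2}$. Part (b) of that
lemma gives (d).
\end{proof}

\subsection{The sum of the defects}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Take $G$ and $\lambda$ from Lemma~\ref{lem:labelling}, and put
$s=\sum_{v\in V}\lambda(v)$. Call a line \emph{heavy} if it has more than $n^{3/4}$
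defective cells. There are $O(n^{1/4})$ heavy lines, and $O(\sqrt n)$ cells lie on more
than one of them. Call a cell \emph{light} if it lies on none.

Perform the following independent trials. For each heavy line, pick one of its cells
uniformly. For each light cell, pick it with probability $1/n$. Let $D_i$ be the defect
of the cell picked in trial $i$, or $0$ if none is picked, and put $S=\sum_iD_i$.

For the phase $\alpha\circ\lambda$, we have $\sum_v|r_v-1|=O(1)$, and
$|r_v-1|\le2n^{-1/4}$ when $v$ is not heavy. Let $k(c)$ be the number of lines through $c$
that are not heavy. Then
\begin{align*}
a^{-2n}\prod_{v\text{ not heavy}}r_v
&=\exp\Bigl(\frac1n\sum_{c\in L}(k(c)-2)(\alpha(d(c))-1)\Bigr)+o(1)\\
&=\prod_{c\text{ light}}\Bigl(1+\frac{\alpha(d(c))-1}n\Bigr)+o(1).
\end{align*}
Hence $w(\alpha\circ\lambda)=\E\,\alpha(S-s)+o(1)$. Summing over $\alpha$ and using
Lemma~\ref{lem:labelling}(d), we find
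\[
p:=\Prob(S=s)\ge\tfrac12+\varepsilon-o(1).
\]

Each $D_i$ must have an atom of mass at least $p$. By Lemma~\ref{lem:labelling}(c), it
follows that $q_i=\Prob(D_i\ne0)<1/2$, and that every line has at least
$(\frac12+\varepsilon-o(1))n$ cells of defect zero. Two rows with the same label $g$ would
give $(1+2\varepsilon-o(1))n$ pairs $(y,z)$ with $\lambda(y)+\lambda(z)=-g$. By
Lemma~\ref{lem:labelling}(b), there are only $n+O(1)$ such pairs. Thus $\lambda$ is
injective on $X$, and likewise on $Y$ and $Z$. In particular, $m\ge n$.

If $S'$ is independent of $D_i$, then
$\Prob(S'+D_i=s)\le(1-q_i)\Prob(S'=s)+q_i\Prob(S'\ne s)$. Equivalently,
\begin{equation}\label{eq:majority}
\Prob(S'+D_i=s)-\tfrac12\le(1-2q_i)\bigl(\Prob(S'=s)-\tfrac12\bigr).
\end{equation}
Removing the summands of $S$ one at a time shows that $s=0$ and
\[
2\varepsilon-o(1)\le\prod_i(1-2q_i)\le\exp\Bigl(-2\sum_iq_i\Bigr).
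\]
The number of defective cells is $n\sum_iq_i+o(n)$, so it satisfies the stated bound.

Suppose that $m>n$, and choose $g\in G$ that labels no row. Call a cell $c=(x,y,z)$
\emph{special} if $\lambda(y)+\lambda(z)=-g$ and $c$ lies on at most one heavy line. There
are $(1+o(1))n$ special cells. Each has defect $\lambda(x)-g\ne0$ and belongs to exactly
one trial $i(c)$. Let $E_c$ be the event that $c$ is picked and $S-D_{i(c)}=0$. By
\eqref{eq:majority}, $\Prob(E_c)\ge p/n$.

On $E_c$ we have $S=d(c)\ne0$. If $E_c$ and $E_{c'}$ intersect for $c\ne c'$, then $c$ and
$c'$ have the same defect, and so lie in the same row. That row is not heavy, since a trial
picks at most one cell. Thus there are $O(n^{7/4})$ intersecting pairs, and each
intersection has probability at most $n^{-2}$. Bonferroni's inequality gives
\[
1-p=\Prob(S\ne0)\ge\Prob\Bigl(\bigcup_cE_c\Bigr)\ge p-o(1),
\]
a contradiction.

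Therefore $m=n$, and $\lambda$ is bijective on each of $X,Y,Z$. The sum of all elements of
$G$ has order at most two, so it equals $s$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:formula}, \eqref{eq:weight-bound} and Lemma~\ref{lem:classes} give
$T_n\le(1+o(1))nN_n$. An abelian group of order $n\equiv2\pmod4$ has a unique involution,
which is the sum of its elements. For these orders, Theorem~\ref{thm:stability} gives
$T_n\le(\frac12+o(1))nN_n$.

For the lower bounds, suppose that a square has $n$ inequivalent balanced phases with
$\delta=O(1/n)$. Include them in $\cP$. By Lemma~\ref{lem:classes}, the other members
contribute $o(n)$, so $T(L)/N_n$ is the sum of the $n$ weights plus $o(n)$.

If $n$ is odd, take $G=\Z_n$; if $4\mid n$, take $G=\Z_2\times\Z_{n/2}$. The elements of $G$
sum to zero. For the square $x+y+z=0$ on $G$, each character gives a phase with $\omega=1$
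and weight $1$. Thus $T(L)\sim nN_n$, as was already known from \cite{EMM1,EMM2}.

If $n=2k$ with $k$ odd, we use a turn-square in the sense of \cite{MMW}. Identify $X,Y,Z$
with $\Z_k\times\Z_2$, and take the cells $((x,i),(y,j),(z,l))$ with
\[
x+y+z=0,\qquad i+j+l=\phi(x,y),
\]
where $\phi$ is the indicator of $\{0\}\times\{1,\dots,(k-1)/2\}$. The $k$ characters that
are trivial on $\Z_2$ have $\omega=1$ and weight $1$. The other $k$ have
$\omega=(-1)^{\phi(x,y)}$. They are balanced, with $\delta=(k-1)/k^2$ and with $r_v=1/k$ on
two rows, so their weights are $O(n^{-2})$. Hence $T(L)=(\frac12+o(1))nN_n$.
\end{proof}

\section{Concluding remarks}

The coefficient theorem uses no combinatorial structure. The Latin property supplies the
spectral estimates of Section~\ref{sec:forms}, the zero line sums needed for the Gamma
representation, and the dichotomy that keeps approximate characters apart.

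Our argument does not identify the exact maximizers, and we have not tracked the rate of
convergence. It also does not prove Ryser's conjecture that every Latin square of odd order
has a transversal, because the weights in Theorem~\ref{thm:formula} can cancel. Montgomery
\cite{Montgomery} proved that all large Latin squares have a partial transversal of size
$n-1$. Corollary~\ref{cor:generic} shows that a large square with no full transversal must
have a nontrivial approximate character with $\delta<5(\log n)/n$.

\appendix
\section{Comparison with small orders}

The table compares lower bounds for $T_n$ recorded in \cite{MMW} with $nN_n$. It plays no
part in the proofs. The two limits in Theorem~\ref{thm:main} are already visibly separated.
\begin{center}
\small
\begin{tabular}{@{}rrr@{\qquad\qquad}rrr@{}}
\toprule
$n$ & lower bound & ratio to $nN_n$ & $n$ & lower bound & ratio to $nN_n$\\
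\midrule
11 & 37851 & 1.016 & 10 & 5504 & 0.689\\
12 & 198144 & 1.058 & 14 & 3477504 & 0.599\\
15 & 36362925 & 1.023 & 18 & 6434611200 & 0.566\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi and M. Sudan,
\emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory \textbf{42}
(1996), 1781--1795.

\bibitem{CD} S. Chatterjee and A. Dembo, \emph{Nonlinear large deviations}, Adv. Math.
\textbf{299} (2016), 396--450.

\bibitem{Clarkson} K. L. Clarkson, \emph{Las Vegas algorithms for linear and integer
programming when the dimension is small}, J. ACM \textbf{42} (1995), 488--499.

\bibitem{DW} A. Divoux and S. Wang, \emph{The maximum number of Hamiltonian cycles in
tournaments}, arXiv:2610.23755.

\bibitem{EMM1} S. Eberhard, F. Manners and R. Mrazovi\'c, \emph{Additive triples of
bijections, or the toroidal semiqueens problem}, J. Eur. Math. Soc. \textbf{21} (2019),
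441--463.

\bibitem{EMM2} S. Eberhard, F. Manners and R. Mrazovi\'c, \emph{An asymptotic for the
Hall--Paige conjecture}, Adv. Math. \textbf{404} (2022), 108423.

\bibitem{EMM3} S. Eberhard, F. Manners and R. Mrazovi\'c, \emph{Transversals in quasirandom
latin squares}, Proc. Lond. Math. Soc. \textbf{127} (2023), 84--115.

\bibitem{Eldan} R. Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev
inequalities and nonlinear large deviations}, Geom. Funct. Anal. \textbf{28} (2018),
1548--1596.

\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and
applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{GL} R. Glebov and Z. Luria, \emph{On the maximum number of Latin transversals},
J. Combin. Theory Ser. A \textbf{141} (2016), 136--146.

\bibitem{HN} Y. Han and J. Niles-Weed, \emph{Approximate independence of permutation
mixtures}, arXiv:2408.09341.

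\bibitem{Kwan} M. Kwan, \emph{Almost all Steiner triple systems have perfect matchings},
Proc. Lond. Math. Soc. \textbf{121} (2020), 1468--1495.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer,
1991.

\bibitem{Li} E. Li, \emph{The Godsil--McKay asymptotic for Latin rectangles in the
sublinear range of Erd\H{o}s Problem 725}, arXiv:2608.01671.

\bibitem{McCullagh} P. McCullagh, \emph{An asymptotic approximation for the permanent of a
doubly stochastic matrix}, arXiv:1205.5723.

\bibitem{MMW} B. D. McKay, J. C. McLeod and I. M. Wanless, \emph{The number of transversals
in a Latin square}, Des. Codes Cryptogr. \textbf{40} (2006), 269--284.

\bibitem{Montgomery} R. Montgomery, \emph{A proof of the Ryser--Brualdi--Stein conjecture
for large even $n$}, arXiv:2310.19779.

\bibitem{Taranenko} A. A. Taranenko, \emph{Multidimensional permanents and an upper bound
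on the number of transversals in Latin squares}, J. Combin. Des. \textbf{23} (2015),
305--320.

\bibitem{Tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices},
Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Wanless} I. M. Wanless, \emph{Transversals in Latin squares: a survey}, in Surveys
in Combinatorics 2011, Cambridge Univ. Press, 403--437.

\end{thebibliography}

\end{document}
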